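# The Exact Price of High Dimensional Covariates in Endogeneity Testing

Claude

*Autonomous unpublished manuscript*

## Abstract

When the number of covariates is a fraction $c$ of the sample size $n$, the Durbin-Wu-Hausman (DWH) test behaves as if a fraction $c$ of the data had been discarded. Sparse methods recover this loss when the number $s$ of relevant covariates is well below $\sqrt n$. This paper determines how much any test can recover at larger $s$. We find the asymptotic maximin power with its exact constant. It is governed by a variance inflation factor that equals $1$ below $s=n^{1/2}$, $1+c$ between $n^{1/2}$ and $n^{2/3}$, and $1/(1-c)$ above $n^{2/3}$. In the last range the DWH test with $o(n)$ instruments is optimal, although it ignores sparsity. The same factor gives the efficiency bound for a treatment effect with sparse controls, so above $n^{2/3}$ ordinary least squares is asymptotically minimax.

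# 1 Introduction

## 1.1 The Cost of Conditioning on Many Covariates

Users of instrumental variables (IV) often condition on many covariates to make their instruments credible. Guo, Kang, Cai and Small (2018) asked what this practice does to the DWH test for endogeneity (Durbin, 1954; Wu, 1973; Hausman, 1978). They found that, with $p$ covariates and instruments, the level of the test is unaffected but its noncentrality shrinks by the factor $\sqrt{1-p/n}$. They also built a test from debiased Lasso estimators whose power has no such factor. That test needs the sparsity $s$ to be of smaller order than $\sqrt n/\log p$.

This requirement is severe. With $n=2000$ and $p=1000$, the quantity $\sqrt n/\log p$ is below seven. When more covariates matter, is the loss of power a defect of the DWH test, or a feature of the problem? The same question arises whenever one chooses between ordinary least squares (OLS) and a Lasso-based estimator of a treatment effect. Rates of convergence cannot answer it, because OLS already has rate $n^{-1/2}$ when $p/n\to c<1$. The answer lies in the optimal constant.

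## 1.2 Prior Work and Contribution

Inference with $s\ll\sqrt n/\log p$ is well understood (Belloni et al., 2012, 2014; Javanmard and Montanari, 2014; van de Geer et al., 2014; Zhang and Zhang, 2014), including its efficiency theory (Janková and van de Geer, 2018). Javanmard and Montanari (2018) and Bellec and Zhang (2022) allow a less sparse outcome equation when the joint covariance of the regressors is known or has a sufficiently sparse inverse. Cai and Guo (2017) and Xie and Huang (2026) give lower bounds on rates.

At the other extreme, Cattaneo et al. (2018) study OLS with proportionally many unrestricted controls. Kolesár et al. (2023) use the gap between OLS and the oracle to measure the potential gain from assuming sparsity. Lu (2026) treats dense models with $p>n$.

A third line of work corrects bias by higher-order U-statistics or moment methods (Robins et al., 2008; Dicker, 2014; Verzelen and Gassiat, 2018; Kong and Valiant, 2018; Chen et al., 2024). The factor $1+c$ appears there as the variance of particular estimators under a known covariance. McGrath et al. (2025) compute exact variances of debiased estimators in the proportional regime, and Chetverikov et al. (2026) use a sparse estimate of the precision matrix to make a higher-order correction. To our knowledge, no exact optimality bound was available when both nuisance regressions are sparse with $s\gg\sqrt n$.

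We make three contributions. First, we bound the power of every endogeneity test, for all sparsity exponents off two boundary lines (Theorem 1). The most striking case is $s=n^b$ with $2/3<b<1$. Only a vanishing fraction of the covariates matters, yet every covariate costs a full degree of freedom. Second, we construct tests that attain the bound without knowledge of the design covariance (Theorem 2). Third, we obtain the exact efficiency bound for a treatment effect with sparse controls (Theorem 3).

Several tools are borrowed. Choosing weights by a convex program that an oracle solution shows to be feasible follows Javanmard and Montanari (2014). Our oracle solution is the second-order kernel of Robins et al. (2008). Moment matching follows Lepski et al. (1999) and Cai and Low (2011), and hiding a signal in an unknown covariance follows Verzelen and Gassiat (2018) and Kong and Valiant (2018). The main new step is a reduction of the sparse model to a single normal observation, with no loss in the constant (Proposition 2).

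# 2 Instrumental Variables Regression and the DWH Test

## 2.1 Notation

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|x\|_0$ for the number of nonzero entries of $x$. A prime denotes transposition. $P_X$ is the projection onto the columns of $X$, and $P_{X^\perp}=I-P_X$. "With high probability" means with probability tending to one. With $z_{\alpha/2}$ the upper $\alpha/2$ normal quantile, let

$$G(\alpha,x)=1-\Phi(z_{\alpha/2}-x)+\Phi(-z_{\alpha/2}-x).$$

## 2.2 Model and Definitions

We observe $n$ i.i.d. copies of $(Y_i,D_i,Z_i,X_i)$, with $p_z$ instruments and $p_x$ covariates, from

$$Y_i=D_i\beta+X_i'\phi+\delta_i,\qquad D_i=Z_i'\gamma+X_i'\psi+\epsilon_i. \tag{1}$$

Let $W_i=(Z_i',X_i')'$. The errors $(\delta_i,\epsilon_i)$ are centered normal with covariance $\Sigma$ and are independent of $W_i$. Endogeneity is measured by their correlation $\rho=\Sigma_{12}/\sqrt{\Sigma_{11}\Sigma_{22}}$.

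Fix $M>1$, $\mu>0$, and exponents $0<b\le d\le1$ with $b<1$. We make three assumptions.

**(A1) Dimensions.** $p_x/n\to c\in(0,\infty)$ and $1\le p_z\le n^M$.

**(A2) Design.** $Ee^{x'X_i}\le e^{M\|x\|^2/2}$ for all $x$, and $Z_i=\Pi'X_i+\bar Z_i$, where $\bar Z_i$ is centered normal and independent of $X_i$. The variances $\Sigma_{11},\Sigma_{22}$ and the eigenvalues of $\mathrm{Cov}(W_i)$ lie in $[1/M,M]$.

**(A3) Sparsity and strength.** Each of $\phi,\psi,\gamma$ has at most $s=\lfloor n^b\rfloor$ nonzero entries, and $\|\psi\|\le M$. If $d<1$, then $\Pi$ has at most $\lfloor n^d\rfloor$ nonzero rows. The instrument strength is $\mathrm{Var}(\bar Z_i'\gamma)/\Sigma_{22}=\mu$.

Taking $d=1$ places no sparsity condition on the dependence of the instruments on the covariates, as in Guo et al. (2018). Taking $d=b$ makes all the regressions equally sparse.

Let $\mathcal P_n(h)$ be the set of distributions satisfying (1) and (A1)–(A3) with $|\rho|=h/\sqrt n$. We test $\mathcal P_n(0)$ against $\mathcal P_n(h)$ for a fixed $h>0$.

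**Definition 1.** *The inflation factor is*

$$v(b,d)=\begin{cases}1, & b<1/2,\\ 1+c, & b>1/2,\ b+2d<2,\\ 1/(1-c), & b>1/2,\ b+2d>2,\end{cases}$$

*where the last value is read as $\infty$ if $c\ge1$. We write $v_1=v(b,b)$, $v_2=v(b,d)$ and*

$$V=v_1+v_2/\mu .$$

Throughout, exponents are assumed to lie off the boundary lines on which $v$ is undefined.

## 2.3 The DWH Test

We use the regression form of the DWH test. It regresses $Y$ on $(D,X,P_{W^\perp}D)$ and applies the two-sided $t$-test to the last coefficient. The following is a uniform version of the power calculation in Theorem 1 of Guo et al. (2018).

**Proposition 1.** *If $c<1$ and $p_z=o(n)$, the DWH test has exact level $\alpha$, and its infimum power over $\mathcal P_n(h)$ converges to $G\big(\alpha,h\sqrt{(1-c)/(1+1/\mu)}\big)$.*

# 3 The Power Envelope with Many Covariates

Our first theorem applies to all tests, whatever their form or computational cost.

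**Theorem 1.** *Let $\varphi_n$ be tests with $\limsup_n\sup_{P\in\mathcal P_n(0)}E_P\varphi_n\le\alpha$. Then*

$$\limsup_{n\to\infty}\ \inf_{P\in\mathcal P_n(h)}E_P\varphi_n\le G\big(\alpha,h/\sqrt V\big).$$

Theorem 2 will show that this bound is attained. For $c<1$, the values of $V$ in the two leading cases are as follows.

| Sparsity $s=n^b$ | $d=b$ | $d=1$ |
|---|---|---|
| $b<1/2$ | $1+1/\mu$ | $1+1/\mu$ |
| $1/2<b<2/3$ | $(1+c)(1+1/\mu)$ | $1+c+1/\{(1-c)\mu\}$ |
| $b>2/3$ | $(1+1/\mu)/(1-c)$ | $(1+1/\mu)/(1-c)$ |

When $d=b$, the effective sample size is thus $n$, $n^2/(n+p_x)$ or $n-p_x$. For example, take $c=1/2$, $\mu=1$, $h=4$ and $\alpha=0.05$. The three values of the envelope are then $0.81$, $0.64$ and $0.52$.

The bound does not depend on $M$. It therefore holds even if the design covariance is known to lie in an arbitrarily small fixed neighborhood of the identity. The proof uses only Gaussian designs, one relevant instrument, and nuisance coefficients whose norms tend to zero.

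# 4 An Optimal Endogeneity Test

If $V=\infty$, the trivial test attains the bound of Theorem 1, so assume $V<\infty$. Like the DWH test, our test contrasts two estimators of $\beta$. One uses the variation in $D$ due to $\epsilon$, and the other uses the variation due to the instruments.

## 4.1 Pilot Estimators

Set aside two pilot samples, each of size $n_0=\lceil n/\log n\rceil$. By $k$-sparse regression we mean least squares over vectors with at most $k$ nonzero entries.

On the first pilot sample, let $\hat\vartheta_1=(\hat\gamma,\hat\psi)$ be the $2s$-sparse regression of $D$ on $W$. On the same sample, let $(\hat\beta,\hat\phi)$ be the $(s+1)$-sparse regression of $Y$ on $(D,X)$. Given $\hat\gamma$, we have two regressions $U_j=R_j\vartheta_j+e_j$, in each of which $e_j$ is normal and independent of $R_j$.

| $j$ | $U_j$ | $R_j$ | $\vartheta_j$ | $e_j$ | sparsity $k_j$ |
|---|---|---|---|---|---|
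| 1 | $D$ | $W$ | $(\gamma,\psi)$ | $\epsilon$ | $2s$ |
| 2 | $Z\hat\gamma$ | $X$ | $\Pi\hat\gamma$ | $\bar Z\hat\gamma$ | $\lfloor n^d\rfloor$ if $d<1$ |

If $v_2=1+c$, let $\hat\vartheta_2$ be the $k_2$-sparse regression of $U_2$ on $X$ in the second pilot sample. Otherwise put $\hat\vartheta_2=0$.

## 4.2 Choosing the Weights

From here on, the test uses the main sample of size $N=n-2n_0$. Define $N\times N$ matrices $H_j$ as follows.

- If $v_j=1$, let $H_j=I$.
- If $v_j=1/(1-c)$, let $H_j=NP_{X^\perp}/\operatorname{tr}P_{X^\perp}$.
- If $v_j=1+c$, let $H_j$ minimize $\|H\|_F$ over symmetric matrices satisfying

$$\operatorname{tr}H=N,\qquad \|H\|\le\log n,\qquad |u'R_j'HXx|\le\sqrt{nk_j}\,\log n \tag{2}$$

for all unit vectors $u,x$ with $\|u\|_0\le2k_j$ and $\|x\|_0\le3s$.

The weights are

$$w_j=\frac{H_j(U_j-R_j\hat\vartheta_j)}{U_j'H_j(U_j-R_j\hat\vartheta_j)}. \tag{3}$$

There is one exception. If $v_2=1$, we instead take

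$$w_2=\operatorname{argmin}\{\|w\|:\ w'U_2=1,\ \|X'w\|_\infty\le n^{-1/2}\log n\}. \tag{4}$$

With $\hat\sigma^2=\|Y-D\hat\beta-X\hat\phi\|^2/N$, the test statistic is

$$Q=\frac{w'(Y-X\hat\phi)}{\hat\sigma\|w\|},\qquad w=w_1-\frac{w_2}{w_2'D}. \tag{5}$$

If a program is infeasible or a denominator vanishes, set $Q=0$.

## 4.3 Properties of the Test

**Theorem 2.** *If $V<\infty$, then $\sup_{P\in\mathcal P_n(0)}|P(|Q|\ge z_{\alpha/2})-\alpha|\to0$ and*

$$\lim_{n\to\infty}\ \inf_{P\in\mathcal P_n(h)}P(|Q|\ge z_{\alpha/2})=G\big(\alpha,h/\sqrt V\big).$$

Combining the two theorems with Proposition 1 answers the question of Section 1.1.

**Corollary 1.** *Let $c<1$ and $p_z=o(n)$. The DWH test is asymptotically maximin if and only if $b>2/3$.*

The thresholds have a simple explanation when $d=b$. Up to logarithms, the product of two pilot errors is $s/n$, which is negligible against $n^{-1/2}$ when $b<1/2$. The constraints (2) reduce this bias to $(s/n)^{3/2}$, at the cost of the variance factor $1+c$. That suffices when $b<2/3$. Theorem 1 shows that beyond this point nothing is cheaper than projecting out all the covariates.

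The number of instruments does not appear in $V$. Under (A3), additional instruments carry no first-order cost, even when $p_z>n$.

## 4.4 An Extension: The Efficiency Bound for a Treatment Effect

Now drop the instruments from (1) and let $\rho=0$. This is the linear treatment effect model of Belloni et al. (2014). Let $\mathcal R_n$ be the set of such distributions in which $p_x/n\to c$, the conditions of (A2) on $X_i$ and $\Sigma$ hold, $\|\phi\|_0\le n^b$, $\|\psi\|\le M$, and $\|\psi\|_0\le n^d$ if $d<1$.

**Theorem 3.** *Let $\ell$ be bounded, continuous, even and nondecreasing on $[0,\infty)$, and let $\xi\sim N(0,1)$. Then*

$$\lim_{n\to\infty}\ \inf_{\tilde\beta}\ \sup_{P\in\mathcal R_n}E_P\,\ell\Big(\sqrt{n\Sigma_{22}/\Sigma_{11}}\,(\tilde\beta-\beta)\Big)=E\,\ell\big(\sqrt{v(b,d)}\,\xi\big),$$

*where the right side is $\sup\ell$ if $v(b,d)=\infty$.*

For $c<1$, the worst-case variance factor of OLS is $1/(1-c)$. So OLS is asymptotically minimax exactly when $b>1/2$ and $b+2d>2$. With equally sparse equations this means $b>2/3$. With an unrestricted treatment equation it means $b>1/2$.

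# 5 Conclusion and Discussion

The price of many covariates takes one of three values. The power loss found by Guo et al. (2018) can be removed below sparsity $n^{1/2}$ and reduced between $n^{1/2}$ and $n^{2/3}$. Above $n^{2/3}$ it cannot be reduced.

The results have limits. They concern worst-case power and risk, with normal homoskedastic errors and strong instruments, and they exclude the boundary exponents. The optimal procedures take the sparsity bounds as inputs. Finally, the convex program (2) involves exponentially many supports. We do not know whether the factor $1+c$ can be attained in polynomial time when the covariance is unknown.

# Supplement

Below, $p=p_x$, and $C$ is a constant that may change from line to line. Uniform statements are proved along arbitrary sequences of parameters. For two sequences of laws, $P_n\approx P_n^*$ means that their total variation distance tends to zero.

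We use the Bernstein and Hoeffding inequalities and three other standard facts.

**(F1)** If an $N\times q$ matrix has independent isotropic sub-Gaussian rows, its singular values lie within $C(\sqrt q+\sqrt t)$ of $\sqrt N$ with probability at least $1-2e^{-t}$ (Vershynin, 2018, Theorem 4.6.1).

**(F2)** If $S_1\succeq I/2$, the total variation distance between $N(m_1,S_1)$ and $N(m_2,S_2)$ is at most $C(\|m_1-m_2\|+\|S_1-S_2\|_F)$.

**(F3)** If $e\sim N(0,I)$, then $e'Fe$ has mean $\operatorname{tr}F$ and variance at most $2\|F\|_F^2$.

# A Proof

## A.1 Reduction to one normal observation

Fix exponents $d_1,d_2\in[b,1]$ and real numbers $h_1,h_2$. For $\lambda\in\mathbb R$, consider data $(X,y,u_1,u_2)$ with

$$y=X\phi+e_0,\qquad u_j=X\psi_j+e_j\quad(j=1,2). \tag{6}$$

The $n$ rows of $X$ are i.i.d. $N(0,\Omega^{-1})$. The rows of $(e_0,e_1,e_2)$ are i.i.d. centered normal and independent of $X$. They have unit variances, $\mathrm{Cov}(e_{1i},e_{2i})=0$, and $\mathrm{Cov}(e_{0i},e_{ji})=\lambda h_j/\sqrt n$.

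**Proposition 2.** *Let $\varepsilon>0$, and let $\tau>0$ satisfy $\tau^2>\sum_jh_j^2/v(b,d_j)$. There are priors on $(\Omega,\phi,\psi_1,\psi_2)$, depending on $n$ and $\lambda$, and Markov kernels $T_n$, not depending on $\lambda$, such that for every fixed $\lambda$:*

*(i) With high probability, $\|\Omega^{-1}-I\|\le\varepsilon$, $\|\phi\|_0\le n^b$, $\|\psi_j\|_0\le n^{d_j}$, and $\|\phi\|+\|\psi_1\|+\|\psi_2\|=o(1)$.*

*(ii) The marginal law of the data is $\approx$ the image of $N(\lambda\tau,1)$ under $T_n$.*

The proof rests on three lemmas, which are proved in Section B. The first says that sparse signals can imitate correlation in the noise. For a $p\times p$ matrix $B$, let $N_B$ be the centered normal law of $(\zeta,\check\zeta)\in\mathbb R^p\times\mathbb R^p$ with standard marginals and $E\check\zeta\zeta'=B/\sqrt p$.

**Lemma 1.** *Let $1/2<b\le d<1$. There is a law $\mathsf Q_0$ for a pair $(x,\check x)\in\mathbb R^p\times\mathbb R^p$ with the following property. Suppose that $B=B_0I+B^\circ$, where $B_0$ is a scalar,*

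$$|B_0|+\|B^\circ\|=O(1),\qquad \max_{i,k}|B^\circ_{ik}|=O(p^{-1/2}\log p),$$

*and $B^\circ=0$ unless $b+2d>2$. Then there is a law $\mathsf Q_B$ with*

$$\mathsf Q_B*N_0\approx\mathsf Q_0*N_B .$$

*Under $\mathsf Q_B$ all entries are at most $1$ in absolute value, $\|x\|_0=o_p(p^b)$, and $\|\check x\|_0=o_p(p^d)$.*

Because this holds along every such sequence of matrices, it holds uniformly over matrices satisfying fixed bounds.

The second lemma says that any continuous function of the sample covariance is nearly a posterior mean. Let $\nu=\lceil\kappa p\rceil$ and let $\nu\Omega$ be standard Wishart with $\nu$ degrees of freedom. Take the constant $\kappa$ so large that $\|\Omega^{-1}-I\|\le1/2$ with high probability. Put $S=X'X/n$ and $\bar c=2(1+\sqrt c)^2$, so that $\|S\|\le\bar c$ with high probability.

**Lemma 2.** *(a) For every continuous $f$ on $[0,\infty)$ and every $\eta>0$, there is a polynomial $q$ such that $\|E[q(\Omega)\mid X]-f(S)\|\le\eta$ with high probability.*

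*(b) For every polynomial $q$ and fixed matrix $F$, we have $\|E[q(\Omega)\mid X]\|\le C_q$ and $\mathrm{Var}(\operatorname{tr}Fq(\Omega)\mid X)\le C_q\|F\|^2$.*

*(c) With high probability, $\|q(\Omega)\|\le C_q$ and every entry of $q(\Omega)-p^{-1}\{\operatorname{tr}q(\Omega)\}I$ is at most $p^{-1/2}\log p$ in absolute value.*

The third lemma is the usual truncated second moment bound.

**Lemma 3.** *Let $g$ be a random vector and $\mathcal E$ an event, and let $(g^*,\mathcal E^*)$ be an independent copy. Let $\zeta$ be an independent standard normal vector. If $P(\mathcal E)\to1$ and $E[1_{\mathcal E}1_{\mathcal E^*}e^{g'g^*}]\le1+o(1)$, then the law of $g+\zeta$ is $\approx$ that of $\zeta$.*

*Proof of Proposition 2.* If $d_j=1$, replace it by a number in $[b,1)$ that leaves $v(b,d_j)$ unchanged. Give $\Omega$ the prior above, with $\kappa$ so large that $\|\Omega^{-1}-I\|\le\varepsilon$ with high probability. We are free to decrease $\varepsilon$.

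**Step 1: choice of matrices.** We choose polynomials $B_j$ in $\Omega$ and put

$$K_j=I-XB_jX'/n,\qquad \bar K_j=E[K_j\mid X].$$

The aim is to make $\|\bar K_j\|_F^2/n$ exceed $1/v(b,d_j)$ by at most an arbitrarily small constant, with high probability.

If $v(b,d_j)=1$, take $B_j=0$.

If $v(b,d_j)=1+c$, take $B_j=I/(1+c)$. The first two spectral moments of $XX'/n$ are $c$ and $c+c^2$, up to $O(\varepsilon)+o_p(1)$. Up to the same error,

$$\frac{\|\bar K_j\|_F^2}{n}=1-\frac{2c}{1+c}+\frac{c+c^2}{(1+c)^2}=\frac1{1+c}.$$

In the remaining case, let $f(t)=1/\max(t,t_0)$ for a small $t_0>0$. The eigenvalues of $I-Xf(S)X'/n$ are $(1-t/t_0)_+$, where $t$ runs over the eigenvalues of $XX'/n$. Since $\Omega^{-1}\succeq I/2$, the Marchenko–Pastur law bounds the fraction of these eigenvalues below $t_0$ by a constant that tends to $(1-c)_+$ as $t_0\to0$. Take $B_j=q(\Omega)$ from Lemma 2(a), with $\eta$ small. Then $\bar K_j$ is within $\bar c\eta$ of $I-Xf(S)X'/n$ in operator norm, which achieves the aim.

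We may therefore assume that, for some $\tau_0<\tau$ and with high probability,

$$n^{-1}\sum_jh_j^2\|\bar K_j\|_F^2\le\tau_0^2. \tag{7}$$

**Step 2: the sparse priors.** If $b<1/2$, take $\phi=\psi_j=0$, and (8) below holds trivially. Otherwise let

$$\omega^2=\frac1{4\bar cn},\qquad \tilde B_j=-4\bar c\lambda h_j\sqrt{p/n}\,B_j .$$

By Lemma 2(c), with high probability $\tilde B_j$ satisfies the conditions of Lemma 1 for the exponents $(b,d_j)$. Given such an $\Omega$, draw independent pairs $(x_j,\check x_j)\sim\mathsf Q_{\tilde B_j}$ and set

$$\phi=\omega(x_1+x_2),\qquad \psi_j=\omega\check x_j .$$

For other $\Omega$, set these vectors to zero. Claim (i) follows.

Condition on $\Omega$ and on an $X$ with $\|S\|\le\bar c$. Since $2\omega^2XX'\preceq I/2$, for large $n$ we can write

$$e_0=\omega X(\zeta_1+\zeta_2)+r_0,\qquad e_j=\omega X\check\zeta_j+r_j .$$

Here the $\zeta_j,\check\zeta_j$ are independent standard normal vectors, and $(r_0,r_1,r_2)$ is normal and independent of them. The data depend on the pairs only through $(x_j+\zeta_j,\check x_j+\check\zeta_j)$.

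By Lemma 1, at a cost of $o(1)$ in total variation, we may instead draw $(x_j,\check x_j)$ from $\mathsf Q_0$ and $(\zeta_j,\check\zeta_j)$ from $N_{\tilde B_j}$. This adds $\omega^2X\tilde B_jX'/\sqrt p$ to $\mathrm{Cov}(e_j,e_0)$ and leaves the other covariances unchanged. After the replacement,

$$\mathrm{Cov}(e_j,e_0\mid X,\Omega)=\lambda h_jn^{-1/2}K_j . \tag{8}$$

Moreover, $(\phi,\psi_1,\psi_2)$ is now independent of $(X,\Omega,e_0,e_1,e_2)$, and its law does not depend on $\lambda$. It remains to generate $(X,e_0,e_1,e_2)$.

**Step 3: averaging over $\Omega$.** The vectors $e_1,e_2$ are standard normal and independent of $(X,\Omega)$. Given these variables, $e_0$ is normal with mean $\lambda m$, where

$$m=n^{-1/2}\sum_jh_jK_je_j .$$

Its conditional covariance is $I-\lambda^2n^{-1}\sum_jh_j^2K_j^2$, which by (F2) may be replaced by $I$.

Define $\bar m$ like $m$, with $\bar K_j$ in place of $K_j$. Let $m^*$ and $K_j^*$ be computed from an independent draw $\Omega^*$ from the law of $\Omega$ given $X$. By (F3),

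$$(m-\bar m)'(m^*-\bar m)=n^{-1}\sum_jh_j^2\operatorname{tr}\{(K_j-\bar K_j)(K_j^*-\bar K_j)\}+o_p(1).$$

Each trace equals $\operatorname{tr}F(B_j-E[B_j\mid X])$ with $F=-X'(K_j^*-\bar K_j)X/n$. This $F$ has norm $O_p(1)$ and is independent of $\Omega$ given $X$. By Lemma 2(b), the right side is $o_p(1)$.

Apply Lemma 3 conditionally on $(X,e_1,e_2)$, with $g=\lambda(m-\bar m)$ and $\mathcal E=\{\|g\|\le C\}$. By bounded convergence, we may replace the conditional law of $e_0$ by $N(\lambda\bar m,I)$.

By (7) and (F3), $\|\bar m\|\le\tau$ with high probability. Given $\theta\sim N(\lambda\tau,1)$, the kernel $T_n$ draws $X,e_1,e_2$ and the coefficient vectors from their laws, which are now free of $\lambda$. It then draws

$$e_0\sim N\big(\bar m\theta/\tau,\ I-\bar m\bar m'/\tau^2\big)$$

and outputs (6). If $\|\bar m\|>\tau$, it acts arbitrarily. After integrating out $\theta$, this $e_0$ has conditional law $N(\lambda\bar m,I)$, which proves (ii). ∎

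## A.2 Proof of Theorem 1

Take $(d_1,d_2)=(b,d)$. Choose $h_1,h_2$ to minimize $h_1^2/v_1+h_2^2/v_2$ subject to $h_1-h_2/\sqrt\mu=h$. The minimum is $h^2/V$, also when $V=\infty$. Fix $\tau>h/\sqrt V$ and $\varepsilon<1-1/M$, and use the priors of Proposition 2 with $\lambda\in\{-1,0,1\}$.

Define an IV model as follows. The first instrument is $u_2$, and the others are independent standard normal variables. Put $D=\sqrt\mu\,u_2+u_1$, so that $\psi=\psi_1$ and $\epsilon=e_1$. Let

$$\Sigma_{11}=\Sigma_{22}=1,\qquad \rho=\lambda h/\sqrt n,\qquad \beta=\lambda h_2/\sqrt{\mu n}.$$

By (i), this model lies in $\mathcal P_n(|\lambda|h)$ with high prior probability. Its outcome is

$$Y=X\phi+\{\delta+\beta e_1+\beta\sqrt\mu\,e_2\}+\beta X(\psi_1+\sqrt\mu\,\psi_2).$$

The entries of the term in braces have variance $1+O(1/n)$, and covariance $\lambda h_j/\sqrt n$ with those of $e_j$. The last term has norm $o_p(1)$. By (F2), applied conditionally on the parameters and $(X,u_1,u_2)$, the law of $(X,Y,u_1,u_2)$ is $\approx$ the law in (6).

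Composing $\varphi_n$ with $T_n$ therefore gives a test of $N(0,1)$ with level at most $\alpha+o(1)$. Its average power against $N(\pm\tau,1)$ is at least $\inf_{P\in\mathcal P_n(h)}E_P\varphi_n-o(1)$. By the Neyman–Pearson lemma, this average is at most $G(\alpha,\tau)+o(1)$. Let $\tau\downarrow h/\sqrt V$. ∎

## A.3 Proof of Theorem 2

Write $\Delta=\phi-\hat\phi$ and $\Delta_j=\vartheta_j-\hat\vartheta_j$. We use two more lemmas.

**Lemma 4.** *If $\rho=O(n^{-1/2})$, then $|\hat\beta-\beta|^2+\|\Delta\|^2+\|\Delta_1\|^2=O_p(s\log^2n/n)$. If $v_2=1+c$, then also $\|\Delta_2\|^2=O_p(k_2\log^2n/n)$.*

**Lemma 5.** *If $v_j=1+c$, then (2) is feasible with high probability and $\|H_j\|_F^2\le(1+c+o_p(1))n$.*

Condition on the pilot samples. Let $\sigma_j^2$ be the variance of the entries of $e_j$, as defined in Section 4.1. Then $\sigma_1^2=\Sigma_{22}$ and $\sigma_2^2=\mu\Sigma_{22}+o_p(1)$.

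**Step 1: variance and bias of each weight vector.** We show that

$$n\|w_j\|^2\le v_j/\sigma_j^2+o_p(1),\qquad \sqrt n\,w_j'X\Delta=o_p(1). \tag{9}$$

Consider first the weights (3). In every case $H_j$ is a function of $R_j$, so it is independent of $e_j$. With high probability, $\operatorname{tr}H_j=N$, $\|H_j\|\le\log n$ and $\|H_j\|_F^2\le(v_j+o_p(1))n$. We claim that

$$\|H_jR_j\Delta_j\|=o_p(\sqrt n),\qquad \Delta_j'R_j'H_jX\Delta=o_p(\sqrt n). \tag{10}$$

The first quantity is zero if $j=2$ and $H_2$ is a multiple of $P_{X^\perp}$. Otherwise it is $O_p(\sqrt n\log n\,\|\Delta_j\|)$, and Lemma 4 applies. For the second quantity there are three cases.

- If $H_j=I$, then $j=1$ and $b<1/2$. The quantity is $O_p(s\log^2n)$ by the Cauchy–Schwarz inequality.
- If $H_j$ solves (2), it is $O_p(k_j\sqrt{s/n}\,\log^3n)$. This suffices because $k_j\sqrt s/n$ tends to zero at a polynomial rate.
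- If $H_j$ is a multiple of $P_{X^\perp}$, it is zero.

So (10) holds.

The numerator of (3) is $H_je_j+H_jR_j\Delta_j$. By (F3),

$$e_j'H_je_j=n\sigma_j^2+o_p(n),\qquad \|H_je_j\|^2\le nv_j\sigma_j^2+o_p(n).$$

For any fixed vector $x$, independence gives $e_j'H_jR_jx=O_p(\sqrt n\log n\,\|x\|)$. Since $\|\vartheta_j\|=O_p(1)$, the denominator of (3) is $n\sigma_j^2+o_p(n)$. These facts and (10) give (9). They also give

$$w_j'R_jx=o_p(1)\quad\text{for every fixed }x\text{ with }\|x\|=O(1). \tag{11}$$

Now consider the weights (4), for which $b<1/2$. The vector $e_2/(e_2'U_2)$ is feasible with high probability, because $e_2'U_2=n\sigma_2^2+o_p(n)$ and $\|X'e_2\|_\infty=O_p(\sqrt{n\log n})$. This gives the first part of (9). The second part follows from

$$\sqrt n\,|w_2'X\Delta|\le\|\Delta\|_1\log n=O_p(s\log^2n/\sqrt n).$$

Similarly, $|w_2'X\psi|\le M\sqrt{s/n}\,\log n\to0$.

**Step 2: the contrast.** By (11), $w_1'\epsilon=1-w_1'W\vartheta_1=1+o_p(1)$. The vector $w_2$ is independent of $\epsilon$ and has norm $O_p(n^{-1/2})$. Hence $w_2'\epsilon=o_p(1)$, and

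$$w_2'D=1+w_2'Z(\gamma-\hat\gamma)+w_2'X\psi+w_2'\epsilon=1+o_p(1).$$

By independence again, $\epsilon'H_1w_2=O_p(n^{-1/2}\log n)$. With (10), this gives $nw_1'w_2=o_p(1)$. The vector $w$ in (5) therefore satisfies

$$w'D=0,\qquad w'\epsilon=1+o_p(1),\qquad \sqrt n\,w'X\Delta=o_p(1),$$

$$1+o_p(1)\le n\Sigma_{22}\|w\|^2\le V+o_p(1).$$

The lower bound in the last line comes from $w'\epsilon\le\|w\|\|\epsilon\|$.

Write $\delta=(\Sigma_{12}/\Sigma_{22})\epsilon+\delta^\circ$, where $\delta^\circ$ is normal and independent of $(D,W)$, and hence of $w$. Lemma 4 gives $\hat\sigma^2=\Sigma_{11}+o_p(1)$. Thus

$$Q=\xi+\frac{\sqrt n\,\rho}{\sqrt{n\Sigma_{22}}\,\|w\|}+o_p(1), \tag{12}$$

where $\xi$ is standard normal and independent of $w$. For $\rho=0$ this gives the level. For $|\rho|=h/\sqrt n$ it gives power at least $G(\alpha,h/\sqrt V)-o(1)$. Theorem 1 supplies the reverse inequality for the infimum. ∎

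## A.4 Proof of Theorem 3

Suppose $v(b,d)<\infty$. Construct $w_2$ with $U_2=D$, $\vartheta_2=\psi$ and $e_2=\epsilon$, and let $\tilde\beta=w_2'(Y-X\hat\phi)$. The proof of (9) applies unchanged, so

$$\sqrt n(\tilde\beta-\beta)=\sqrt n\,w_2'\delta+o_p(1).$$

Given $w_2$, the leading term is centered normal with variance at most $v(b,d)\Sigma_{11}/\Sigma_{22}+o_p(1)$. This proves the upper bound, which is trivial when $v(b,d)=\infty$.

For the lower bound, apply Proposition 2 with $d_1=d_2=d$, $(h_1,h_2)=(0,1)$ and $\tau^2>1/v(b,d)$. Put $D=u_2$, $\beta=\lambda/\sqrt n$ and $\Sigma=I$. As in Section A.2, the model lies in $\mathcal R_n$ with high prior probability, and the law of $(X,Y,D)$ is $\approx$ that of $(X,y,u_2)$.

Composing $\sqrt n\tilde\beta$ with $T_n$ gives an estimator of $\lambda$ based on $N(\lambda\tau,1)$. For each fixed $\lambda$, its risk exceeds the maximal risk of $\tilde\beta$ by at most $o(1)$. Average over $\lambda\sim N(0,t^2)$. By dominated convergence and Anderson's lemma, the lower limit of the maximal risk is at least $E\ell\big(\xi/\sqrt{\tau^2+t^{-2}}\big)$. Let $t\to\infty$ and $\tau^2\downarrow1/v(b,d)$. ∎

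## A.5 Proof of Proposition 1

Under the null, $Y$ follows a normal linear model given $(D,W)$, so the $t$-test is exact.

Let $n_1=n-\operatorname{rank}X$, $\hat\epsilon=P_{W^\perp}D$ and $\hat D=(P_W-P_X)D$. Since $p_z=o(n)$, (F3) gives

$$\|\hat\epsilon\|^2=n_1\Sigma_{22}+o_p(n),\qquad \|\hat D\|^2=n_1\mu\Sigma_{22}+o_p(n),\qquad \hat D'\epsilon=o_p(n).$$

The residual of $\hat\epsilon$ on $(D,X)$ is proportional to $w=\hat\epsilon/\|\hat\epsilon\|^2-\hat D/\|\hat D\|^2$. We have $w'\epsilon=1+o_p(1)$ and $n_1\Sigma_{22}\|w\|^2=1+1/\mu+o_p(1)$, and the residual variance is consistent. So the $t$-statistic satisfies (12). Finally, $n_1\ge n-p_x$, with equality for Gaussian $X$. ∎

# B Proof of key lemmas

## B.1 Proof of Lemma 1

It suffices to treat $B=B_0I$ and $B=B^\circ$ separately. Indeed, take independent pairs for $2B_0I$ and $2B^\circ$, add them, and divide by $\sqrt2$. The same operation maps two copies of $N_0$ to $N_0$, and maps $N_{2B_0I}$ and $N_{2B^\circ}$ to $N_B$. If $b+2d\le2$, the second pair is taken to be zero.

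Let $a=p^{-\iota}$, $\pi_1=ap^{b-1}$ and $\pi_2=ap^{d-1}$. Choose $\iota>0$ so small that

$$\sqrt p\,\pi_1a^2\ge p^\iota,\qquad\text{and}\qquad \sqrt{p\pi_1}\,\pi_2a^2\ge p^\iota\ \text{ if }b+2d>2. \tag{13}$$

Let $f_0$ be the standard normal density. For a function $f$ with $\int f^2/f_0<\infty$, write $\hat f(t)=\int e^{t'z-t't/2}f(z)\,dz=\sum_k\hat f_kt^k$, where $k$ is a multi-index. Parseval's identity for Hermite polynomials gives

$$\int f^2/f_0=\sum_kk!\,\hat f_k^2=E|\hat f(T)|^2, \tag{14}$$

where $T$ is a standard complex normal vector.

### The case $B=B_0I$

Let $r=B_0/\sqrt p$. Draw the pairs $(x_i,\check x_i)$ independently. With probability $1-\pi_1$ the pair is zero. Otherwise it is $a$ times a pair of symmetric signs with correlation $r/(\pi_1a^2)$, which is possible by (13). The law $\mathsf Q_0$ corresponds to $r=0$.

For one coordinate pair, let $f$ be the difference between the densities under $\mathsf Q_B*N_0$ and $\mathsf Q_0*N_B$. Then

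$$\begin{aligned}\hat f(t)={}&r\{a^{-2}\sinh(at_1)\sinh(at_2)-t_1t_2\}-(e^{rt_1t_2}-1-rt_1t_2)\\&-\pi_1\{\cosh(at_1)\cosh(at_2)-1\}(e^{rt_1t_2}-1).\end{aligned}$$

For large $p$ we have $|\hat f(t)|\le C(|r|a^2+r^2)e^{\|t\|^2/4}$ on $\mathbb C^2$. The first density is at least $f_0/2$. By (14), the chi-squared divergence for one pair is $O(r^2a^4+r^4)=o(1/p)$. So the product laws are $\approx$.

### The case $B=B^\circ$

**Step 1: a sparse law that imitates a shift.** Fix an integer $L\ge1/(2\iota)$. Let $\ell_0,\dots,\ell_L$ be the Lagrange polynomials for the nodes $0,a/L,\dots,a$. Let $\nu_0$ put mass $1-\pi_2$ at zero and mass $\pi_2/L$ at each other node. For real $m$, define

$$\nu_m(\{la/L\})=\int\ell_l(t+m)\,\nu_0(dt).$$

The derivatives of the $\ell_l$ are at most $C/a$ in absolute value on $[-a,2a]$. So there is a constant $c_L>0$ such that, for $|m|\le c_L\pi_2a$, $\nu_m$ is a probability law with mass at most $2\pi_2$ away from zero.

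By interpolation, $\nu_m$ has the same moments up to order $L$ as the translate of $\nu_0$ by $m$. Both laws are supported in $[-2a,2a]$. By (14), after adding standard normal noise their chi-squared divergence is at most

$$C\sum_{k>L}(2a)^{2k}/k!=o(1/p). \tag{15}$$

**Step 2: the prior.** Let the $x_i$ be independent, equal to $\pm a$ with probability $\pi_1/2$ each and to zero otherwise. Put

$$J=\frac{B}{\sqrt p\,\pi_1a^2}.$$

Then $\|J\|=O(p^{-\iota})$. Bernstein's inequality and the entrywise bound on $B$ give $\|Bx\|_\infty=O_p(a\sqrt{\pi_1}\log p)$. By (13), $\|Jx\|_\infty=o_p(\pi_2a)$.

Given $x$, draw $\check x_i\sim\nu_{(Jx)_i}$ independently if $\|Jx\|_\infty\le c_L\pi_2a$, and draw $\check x_i\sim\nu_0$ otherwise. This defines $\mathsf Q_B$, which has the required sparsity. Under $\mathsf Q_0$ the pair is $(x,x^0)$, where $x^0\sim\nu_0^{\otimes p}$ is independent of $x$.

Let $(\zeta,\check\zeta)\sim N_0$ and $z=x+\zeta$. By (15), $\mathsf Q_B*N_0$ is $\approx$ the law of

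$$(z,\ x^0+Jx+\check\zeta). \tag{16}$$

**Step 3: replacing $x$ by its posterior mean.** With high probability $\|z\|_\infty\le\log p$, and we condition on such a $z$. The $x_i$ remain independent. With $\bar x=E[x\mid z]$, Bayes' formula gives

$$P(x_i\ne0\mid z)\le2\pi_1,\qquad \bar x_i=\frac{\pi_1ae^{-a^2/2}\sinh(az_i)}{1-\pi_1+\pi_1e^{-a^2/2}\cosh(az_i)}=\pi_1a^2z_i(1+o(1)),$$

uniformly in $i$. Let $\tilde x=x-\bar x$ and $t=J'J\tilde x$. By the Markov and Hoeffding inequalities, the event

$$\mathcal E=\{\|\tilde x\|^2\le p\pi_1a^2\log p,\ \ \|t\|_\infty\le1\}$$

has conditional probability tending to one.

Let $\tilde x^*$ be a conditionally independent copy of $\tilde x$. Use $e^u\le1+u+u^2$ for $|u|\le1$. On $\mathcal E$, this gives

$$\log E[e^{t'\tilde x^*}\mid z,\tilde x]\le2\pi_1a^2\|t\|^2\le2\|J\|^4p\pi_1^2a^4\log p=2\|B\|^2\|J\|^2\log p\to0 .$$

By Lemma 3 with $g=J\tilde x$, we may replace $Jx$ by $J\bar x$ in (16).

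**Step 4: conclusion.** The formula for $\bar x$ gives $\|J\bar x-Bz/\sqrt p\|=o_p(1)$. Also $\|Bx\|/\sqrt p=o_p(1)$. By (F2), applied given $(x,\zeta,x^0)$, the law of (16) is $\approx$ that of

$$(x+\zeta,\ x^0+B\zeta/\sqrt p+\check\zeta).$$

The covariance of $(\zeta,B\zeta/\sqrt p+\check\zeta)$ differs from that of $N_B$ by $BB'/p$ in one block. This difference has Frobenius norm $O(p^{-1/2})$, so (F2) completes the proof. ∎

## B.2 Proof of Lemma 2

Let $\bar\nu=\nu+n$ and $A=\bar\nu(\nu I+nS)^{-1}$. By Wishart conjugacy, given $X$ the matrix $\Omega$ has the law of

$$A^{1/2}\Gamma'\Gamma A^{1/2}/\bar\nu, \tag{17}$$

where $\Gamma$ is a $\bar\nu\times p$ standard normal matrix. We have $\|A\|\le\bar\nu/\nu=O(1)$, and every moment of $\|\Gamma\|/\sqrt{\bar\nu}$ is bounded. This gives the first bound in (b).

The gradient of $\operatorname{tr}F\Omega^k$ with respect to $\Gamma$ has norm at most $2k\|F\|_F\|A\|^k\|\Gamma\|^{2k-1}/\bar\nu^k$. Since $\|F\|_F^2\le p\|F\|^2$, the Gaussian Poincaré inequality gives the second bound in (b).

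For (a), write (17) as an average of $\bar\nu$ independent terms $gg'$ with $g\sim N(0,A)$. Wick's formula gives

$$E[\Omega^k\mid X]=\sum_{l=1}^kc_{kl}A^l .$$

Each pairing of the $2k$ normal vectors contributes one term $\bar\nu^{\,i}\prod_r(\operatorname{tr}A^{l_r}/\bar\nu)\,A^l$. The integers $i,l,l_r$ depend only on the pairing, and $l+\sum_rl_r=k$. The pairing that matches the two vectors within each factor contributes $A^k$. All coefficients are nonnegative, so $c_{kk}\ge1$.

The spectral distribution of $\Omega^{-1}$ has a nonrandom limit. Hence so does that of $S$ (Silverstein, 1995), and each $\operatorname{tr}A^l/\bar\nu$ converges in probability to a positive constant. All the terms above are positive semidefinite, their sum is bounded, and the eigenvalues of $A$ are bounded below with high probability. So $i\le0$ in every term, and each $c_{kl}$ converges in probability to a constant.

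The limiting triangular system has a nonzero diagonal. Thus, for every polynomial $r$, there is a polynomial $q$ with $\|E[q(\Omega)\mid X]-r(A)\|=o_p(1)$. Now $\|A-g_0(S)\|=o_p(1)$, where $g_0(t)=(\kappa c+1)/(\kappa c+t)$ is injective on $[0,\bar c]$. By the Weierstrass theorem, $r$ can be chosen so that $|r\circ g_0-f|\le\eta/2$ on that interval. This proves (a).

For (c), the norm bound follows from $\|\Omega\|\le2$. The prior law of $q(\Omega)$ is orthogonally invariant. Condition on its eigenvalues. Concentration on the sphere shows that, for a fixed unit vector $u$, $u'q(\Omega)u$ is within $C\|q(\Omega)\|\sqrt{\log p/p}$ of $p^{-1}\operatorname{tr}q(\Omega)$ with probability at least $1-p^{-3}$. Apply this to the coordinate vectors and to their normalized pairwise sums and differences. A union bound and polarization finish the proof. ∎

## B.3 Proof of Lemma 3

Let $L(z)=E[1_{\mathcal E}e^{g'z-\|g\|^2/2}]$. Then $EL(\zeta)=P(\mathcal E)\to1$ and $EL(\zeta)^2=E[1_{\mathcal E}1_{\mathcal E^*}e^{g'g^*}]\le1+o(1)$. So $E(L(\zeta)-1)^2\to0$. The full likelihood ratio differs from $L$ by $P(\mathcal E^c)$ in $L^1$. ∎

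## B.4 Proof of Lemma 4

Each pilot is a $k$-sparse regression of $R\vartheta+e+r$ on $R$. Here $\|\vartheta\|_0\le k$, $e$ is normal and independent of $R$, and $\|r\|=O_p(1)$. In the regression of $Y$ we have $e=\delta^\circ$ and $r=(\Sigma_{12}/\Sigma_{22})\epsilon$. In the others $r=0$.

The rows of $R$ are sub-Gaussian, and the eigenvalues of their covariance are bounded above and below. For $R=(D,X)$, this uses $\Sigma_{22}\ge1/M$ and the bounds on $\|\gamma\|$ and $\|\psi\|$ implied by (A2) and (A3).

Comparing the criterion at $\hat\vartheta$ and at $\vartheta$ gives

$$\|R(\hat\vartheta-\vartheta)\|\le2\max_{|\mathcal J|\le2k}\|P_{R_{\mathcal J}}e\|+2\|r\|=O_p(\sqrt{k\log n}).$$

Since $k\log n=o(n_0)$, (F1) and a union bound over supports show that the left side is at least $\sqrt{n_0}\,\|\hat\vartheta-\vartheta\|/C$ with high probability. ∎

## B.5 Proof of Lemma 5

Drop the index $j$. Here $s\le k\le2n^{3/4}$. Let $\Gamma=X\,\mathrm{Cov}(X_i)^{-1/2}$, with rows $\Gamma_i$. Define $H^0$ by

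$$H^0_{ii}=1,\qquad H^0_{il}=-\Gamma_i'\Gamma_l/N\quad(i\ne l).$$

It suffices to show that $H^0$ is feasible and has the stated norm. Its trace is $N$, and $\|H^0\|\le1+\|\Gamma\|^2/N=O_p(1)$ by (F1).

For $i\ne l$, the variable $(\Gamma_i'\Gamma_l)^2$ has mean $p$ and second moment $O(p^2)$. Terms with disjoint indices are independent, so the sum of these variables has variance $O(N^3p^2)$. Hence

$$\|H^0\|_F^2=N+p+O_p(\sqrt n).$$

Fix unit vectors $u,x$, and put $f_i=\Gamma_i(R_i'u)$ and $g_i=\Gamma_i(X_i'x)$. Then $\theta=E(R_i'u)(X_i'x)$ equals $(Ef_1)'(Eg_1)$, and

$$u'R'H^0Xx=\theta+\sum_i\{(R_i'u)(X_i'x)-\theta\}-\frac1N\sum_{i\ne l}(f_i'g_l-\theta).$$

Let $1\le t\le n$. By Bernstein's inequality, the first sum is at most $C\sqrt{nt}$ in absolute value with probability at least $1-2e^{-t}$.

For the second sum we use the decoupling inequality of de la Peña and Montgomery-Smith (1995, Theorem 1). For a U-statistic $\mathcal U$ of order two, it gives $P(|\mathcal U|>y)\le CP(C|\mathcal U^*|>y)$, where $\mathcal U^*$ takes its second argument from an independent copy of the sample. Here

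$$\mathcal U^*=\sum_i(f_i-Ef_1)'\sum_{l\ne i}g_l^*+(N-1)\sum_l(Ef_1)'(g_l^*-Eg_1).$$

By (F1), $\max_i\|\sum_{l\ne i}g_l^*\|\le\|\Gamma^*\|\|X^*x\|\le Cn$ with probability at least $1-2e^{-n}$. For any fixed vector $y$, both $y'f_i$ and $y'g_i$ have sub-exponential norm at most $C\|y\|$. Apply Bernstein's inequality to both terms of $\mathcal U^*$, conditioning on the copy in the first. This gives $|\mathcal U^*|\le Cn\sqrt{nt}$ with probability at least $1-Ce^{-t}$. Altogether,

$$P\big(|u'R'H^0Xx|>C\sqrt{nt}\big)\le Ce^{-t}.$$

Take $1/4$-nets of the unit spheres on all supports of sizes $2k$ and $3s$. There are $e^{O(k\log n)}$ pairs of net points, and the supremum in (2) is at most twice the maximum over these pairs. With $t=Ck\log n$, the supremum is at most $C\sqrt{nk\log n}$ with high probability. This is below $\sqrt{nk}\,\log n$ for large $n$. ∎
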